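\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{mainThm}{Theorem}
\newtheorem{mainCor}[mainThm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[subsubsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\zpbr}{\breve{\mathbb{Z}}_p}
\newcommand{\qpbr}{\breve{\mathbb{Q}}_p}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Ainf}{\mathbf{A}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\scrs}{\mathscr{S}}
\newcommand{\scrv}{\mathscr{V}}
\newcommand{\Sh}{\mathbf{Sh}}
\newcommand{\fm}{\mathfrak{m}}
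\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\spf}{Spf}
\DeclareMathOperator{\spa}{Spa}
\DeclareMathOperator{\spd}{Spd}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}

\title[Local model diagrams of all orders]{Local model diagrams of all orders for canonical integral models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that canonical integral models of Shimura varieties always admit scheme-theoretic local model diagrams, as conjectured by Pappas and Rapoport, and that these diagrams lift to smooth morphisms to stacks of truncated displays of every length. No condition is imposed on the prime, the group or the quasi-parahoric level. In particular, Shimura varieties of Hodge type and of abelian type have canonical integral models with these properties, also for $p=2$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
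\tableofcontents

\section{Introduction}

\subsection{Background}
Let $p$ be a prime. Two things are asked of a $p$-adic integral model of a Shimura variety with parahoric level. It should be \emph{canonical}: it should carry a shtuka which identifies its formal completions with those of integral local Shimura varieties. It should also have a \emph{local model diagram} compatible with this shtuka. These are Conjectures 4.2.2 and 4.9.2 of Pappas and Rapoport \cite{PR24}.

For data of Hodge type and any quasi-parahoric level, the first conjecture is the main theorem of Daniels, van Hoften, Kim and Zhang \cite{DvHKZ}. It was extended to abelian type by Daniels--Youcis \cite{DY} for $p>2$, and by Mao--Wu \cite[Theorem D]{MW} for all primes and quasi-parahoric levels. Madapusi--Youcis \cite{MY} treat cases beyond abelian type.

The second conjecture is known in less generality. Building on \cite{KP,KPZ}, it is proved in \cite[Theorem 2]{DvHKZ} for Hodge type data such that $p\nmid 2|\pi_1(G^{\mathrm{der}})|$, the group is $R$-smooth, and the Hodge embedding is very good. For abelian type and $p>2$, the diagrams of \cite{KPZ} involve a torsor under the adjoint group, and they are compared with shtukas in \cite{MW}. Yang \cite{Ya} constructs diagrams in some cases with $p=2$.

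A local model diagram records the relative position of Frobenius. For finer questions one wants smooth morphisms which record Frobenius itself modulo $p^n$. These have been studied by Zhang \cite{Zh}, Xiao--Zhu \cite{XZ} and Shen--Yu--Zhang \cite{SYZ}. At parahoric level the closest work is that of Hoff \cite{Ho}, who uses Pappas's displays \cite{Pa} to construct them for Kisin--Pappas models of Hodge type with $p>2$. In this article we construct all of these structures on every canonical integral model.

\subsection{Main results}
Let $(\mathsf G,\mathsf X)$ be a Shimura datum, $E$ the completion of its reflex field at a place above $p$, and $\mu$ its Hodge cocharacter. Let $\calg$ be a quasi-parahoric model of $G=\mathsf G_{\mathbb Q_p}$, and let $\Sh_K$ be the Shimura variety over $E$ of neat level $K=\calg(\zp)K^p$. Canonical integral models $\{\scrs_K\}_{K^p}$ are understood as in \cite[Definition 4.1.2]{DvHKZ}. If the connected center of $\mathsf G$ has different split ranks over $\mathbb Q$ and $\mathbb R$, then shtukas, torsors and local models are taken for $(\calg^c,\mu^c)$, as in \cite{DY,MW}; we drop the superscript.

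Let $\M$ be the local model, and let $\cL_n$ be the smooth affine group scheme $R\mapsto\calg(W_n(R))$. Ghost components identify its generic fiber with $G^n$. In Theorem \ref{Thm:Higher} we construct a natural $\cL_n$-torsor $\M^{(n)}\to\M$, with generic fiber $\M_E\times G^n$, on which $\cL_{n+1}$ acts by Frobenius conjugation. The quotient $[\M^{(n)}/\cL_{n+1}]$ is our stack of $n$-truncated displays. A \emph{local model diagram of order $n$} is a diagram of $\CO_E$-schemes
\[
\scrs_K\longleftarrow\widetilde{\scrs}^{(n)}_K\xrightarrow{\ q_n\ }\M^{(n)}
\]
in which the left map is an $\cL_{n+1}$-torsor, $q_n$ is smooth and equivariant, and both are induced by the shtuka (Definition \ref{Def:Diagram}). Note that $\M^{(0)}=\M$ and $\cL_1=\calg$.

\begin{mainThm}[Theorem \ref{Thm:Main}]\label{Thm:IntroMain}
Let $p$ be any prime and $\calg$ any quasi-parahoric model.
\begin{enumerate}
\item If $(\mathsf G,\mathsf X)$ is of Hodge type, or more generally of abelian type, there is a canonical integral model $\{\scrs_K\}_{K^p}$ such that each $\scrs_K$ has a local model diagram of every order $n\ge0$.
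\item For an arbitrary Shimura datum, every canonical integral model has this property.
\end{enumerate}
The diagram of order $0$ is a scheme-theoretic local model diagram. Thus \cite[Conjecture 4.9.2]{PR24} holds for every canonical integral model.
\end{mainThm}

Part (1) follows from part (2) and the existence theorems of \cite{DvHKZ,MW}. We do not construct canonical integral models for any new Shimura datum.

\subsubsection{}
Let $k=\overline{\mathbb F}_p$ and $\zpbr=W(k)$, with Frobenius $\sigma$. The shtuka attaches to $x\in\scrs_K(k)$ an element $b_x\in G(\qpbr)$, up to $\sigma$-conjugation by $\calg(\zpbr)$. Call $x$ and $x'$ \emph{$n$-equivalent} if these elements can be chosen so that $b_{x'}b_x^{-1}$ lies in the kernel of $\calg(\zpbr)\to\calg(W_n(k))$.

\begin{mainCor}\label{Cor:Intro}
Every canonical integral model has reduced special fiber. If $\calg$ is parahoric, then each $n$-equivalence class is the set of $k$-points of a smooth locally closed subscheme of $\scrs_{K,k}$, and its closure is a union of classes.
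\end{mainCor}

\subsection{A sketch of the proof of Theorem \ref{Thm:IntroMain}}
A shtuka can only be evaluated on perfectoid rings, so the torsors it defines have no evident reason to be algebraic. In \cite{KP,KPZ,Pa,Ho} algebraicity comes from a $p$-divisible group, and the hypotheses concern the embedding which produces it. We work on the local model instead.

Let $A$ be a completed local ring of $\M$. A point of $A$ with values in a suitable perfectoid ring $B$ is represented by a loop $g\in\calg(W(B^\flat)[1/\xi])$, which has an image $\psi(g)\in G(W(B)[1/p])$. We show that a single element $\gamma\in G(W(A)[1/p])$ agrees with all these images up to Witt vectors whose coordinates tend to zero. We call $\gamma$ a \emph{frame}, and we arrange that it is \emph{horizontal} to first order. These notions are modeled on the module $\widetilde M_1$ of \cite{KP} and the rigid sections of \cite{Pa}, and the small Witt vectors come from Zink \cite{Zi}.

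For Weil restrictions of split groups, we write down the relevant torsors on a splitting model in the sense of \cite{PR05}. We descend them using a Frobenius splitting, and obtain the decay of Witt coordinates from a theorem of Ax. Other groups are embedded in such Weil restrictions, as in \cite{AGLR,KPZ}, with a modification for $p=2$.

A contraction argument then brings every deformation of a shtuka into the normal form $\gamma$, in a unique way (Theorem \ref{Thm:Local}). This identifies the deformation space with $\spd A$. Such an isomorphism was conjectured in \cite{Gl,PR24} and obtained in many cases in \cite{PR26,Ba,It2,Ta}; Bartling \cite{Ba} also proceeds by comparing shtukas with displays. An abstract isomorphism does not suffice here. The normal form trivializes the torsors over each completion, which lets us algebraize them, and it gives a formula for $q_n$ from which smoothness can be read off.

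\subsection{Outline of the paper}
Section \ref{Sec:Prelim} contains recollections and some general lemmas. In Section \ref{Sec:Higher} we construct horizontal frames and the schemes $\M^{(n)}$. In Section \ref{Sec:Canonical} we establish the normal form and prove Theorem \ref{Thm:IntroMain} and Corollary \ref{Cor:Intro}.

\section{Preliminaries}\label{Sec:Prelim}

Until Section \ref{Sub:Construction}, $\calg$ is a parahoric group scheme over $\zpbr$ with generic fiber $G$, and $\mu$ is a conjugacy class of minuscule cocharacters. We fix a finite extension $\breve E/\qpbr$ over which $\mu$ is defined, with ring of integers $\CO$.

\subsection{Recollections on local models}

\subsubsection{}
By \cite{AGLR,GL}, the closure of the Schubert cell of $\mu$ in the Beilinson--Drinfeld Grassmannian $\mathrm{Gr}_{\calg}$ over $\spd\CO$ is represented by a normal flat projective $\CO$-scheme $\M$ with reduced special fiber. It is functorial in $(\calg,\mu)$ and compatible with enlarging $\CO$. It is unchanged by homomorphisms which induce an isomorphism of adjoint groups and preserve the facet. The positive loop group acts on it through an algebraic action of $\calg$. The perfection of $\M_k$ is a closed subscheme of the Witt vector affine flag variety.

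\subsubsection{}\label{Sub:Test}
A \emph{test ring} is an $\CO$-algebra $B=\prod_iC_i^+$, with norm $|x|=\sup_i|x_i|$, such that $|p|<1$. Here each $C_i$ is an algebraically closed, spherically complete nonarchimedean field of characteristic $0$ or $p$, and $C_i^+$ is an open bounded valuation subring. These are rings $R^{\sharp+}$ attached to products of geometric points over $\spd\CO$. They form a basis of the v-topology, so morphisms of v-sheaves may be defined on test rings.

An \emph{integral point} of a scheme is a point with values in a test ring $\CO_C$, where $C$ has characteristic zero. For a Noetherian normal domain $R$ flat over $\zp$, let $\overline R$ be its integral closure in an algebraic closure of its fraction field. Let $\Gamma_R$ be the Galois group, and $P_R$ the $p$-adic completion of $\overline R$, which is a perfectoid ring. We will often use the following consequence of normality: an element of $R[1/p]$ or $P_R[1/p]$ whose values at all integral points are integral lies in $R$, respectively $P_R$.

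\subsubsection{}\label{Sub:Psi}
For a perfectoid $\CO$-algebra $B$, put $\Ainf(B)=W(B^\flat)$. Let $\phi$ be its Frobenius and $\xi$ a generator of the kernel of $\theta\colon\Ainf(B)\to B$. Let $\theta_\infty\colon\Ainf(B)\to W(B)$ be the lift of $\theta$ to a map of $\delta$-rings, and set $\psi=\theta_\infty\circ\phi$. With $w_i$ the ghost components and $F$, $V$ the usual operators on $W(B)$, we have
\[
w_i\psi=\theta\phi^{i+1},\qquad F\psi=\psi\phi,\qquad\psi([x])=[x^\sharp]^p .
\]
Since $\xi$ is distinguished, $\theta_\infty(\xi)$ is $V$ of a unit, so $\psi(\xi)$ is $p$ times a unit. Thus $\psi$ extends to $\Ainf(B)[1/\xi]\to W(B)[1/p]$. The ring $W(B)$ is $p$-torsion free because $B$ is reduced.

For any $\zpbr$-algebra $R$, we make $W(R)$ a $\zpbr$-algebra by composing the canonical map with $\sigma$. Then $\psi$ is $\zpbr$-linear. This convention is used in defining $\cL_n(R)=\calg(W_n(R))$, and it has no effect when $\calg$ is defined over $\zp$.

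If $B=\CO_C$ is a test ring, then $\psi$ is surjective. This is clear in characteristic $p$, and is \cite[Lemma 3.23]{BMS} in characteristic zero. Working factor by factor, we get for every test ring
\begin{equation}\label{Eq:Surj}
\psi\Big(\bigcup_\varpi[\varpi]\Ainf(B)\Big)=\bigcup_\varpi[\varpi^\sharp]W(B).
\end{equation}
Here and below $\varpi$ denotes a pseudouniformizer of $B^\flat$.

\subsubsection{}\label{Sub:Rep}
We say that $g\in\calg(\Ainf(B)[1/\xi])$ \emph{represents} $a\in\M(B)$ if both induce the same map $\spd B\to\mathrm{Gr}_\calg$. Two representatives of $a$ differ by right multiplication by an element of $\calg(\Ainf(B))$, because a perfectoid ring embeds in a product of perfectoid fields. If $h\in\calg(\Ainf(B))$, then $hg$ represents $\theta(h)a$.

Over a test ring every point has a representative, by Ansch\"utz's extension theorem; see \cite{An}, \cite[Proposition 3.2.2]{PR26} and \cite[Section 4]{AGLR}. Moreover $\xi$ is a nonzerodivisor modulo $[\varpi]$. Hence if two representatives $g,g'$ of the same point are congruent modulo $[\varpi]$, then $g^{-1}g'\equiv1$ modulo $[\varpi]\Ainf(B)$.

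\begin{Lem}\label{Lem:Arc}
Let $R$ be as in Section \ref{Sub:Test}, let $P=P_R$, and let $a\in\M(P)$. Then $a$ is induced by a $\calg$-torsor over $\Ainf(P)$ with a trivialization over $\Ainf(P)[1/\xi]$.
\end{Lem}
\begin{proof}
The points of $\spa(P[1/p],P)$ give a test ring $B$ such that $P\to B$ is a $p$-complete arc cover. Choose a representative $g$ over $B$. Its two pullbacks to the perfectoid ring $B\widehat\otimes_PB$ differ by an integral element, which is a descent datum on the trivial torsor. Finite projective $\Ainf(-)$-modules, and hence $\calg$-torsors, satisfy $p$-complete arc descent on perfectoid rings; see \cite{It1} and \cite[Section 2]{Gu}. So the torsor descends, together with the trivialization given by $g$.
\end{proof}

\subsection{Some Bruhat--Tits theory}

\begin{Lem}\label{Lem:BT}
There are homomorphisms $\calg\leftarrow\widetilde\calg\to\calg'$ of parahoric group schemes over $\zpbr$, and a lift $\tilde\mu$ of $\mu$ to $\widetilde G$ defined over $\breve E$, with the following properties.
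\begin{enumerate}
\item The map $\widetilde G\to G$ induces an isomorphism of adjoint groups, and $\widetilde\calg$ and $\calg$ belong to the same facet.
\item We have $\calg'=\Res_{\CO_L/\zpbr}\calh$, where $L\supset\breve E$ is finite Galois over $\qpbr$ and $\calh$ is a split reductive model of $\widetilde G_L$. The map $\widetilde G\to G'$ is the diagonal embedding.
\item The map $\Lie\widetilde\calg_k\to\Lie\calg'_k$ is injective.
\end{enumerate}
\end{Lem}
\begin{proof}
The group $G$ is quasi-split. Choose a maximal split torus whose apartment contains the facet of $\calg$, and a rational point $x$ of that facet. Let $T$ be the centralizer of the torus, and represent $\mu$ by a cocharacter of $T_{\breve E}$. Its norm is a homomorphism $\Res_{\breve E/\qpbr}\mathbb G_m\to T$. Use it to form
\[
\widetilde G=G_{\mathrm{sc}}\rtimes\Res_{\breve E/\qpbr}\mathbb G_m\longrightarrow G .
\]
Let $\tilde\mu$ be the tautological cocharacter of the second factor, and $\widetilde\calg$ the parahoric attached to $x$. The maximal torus $\widetilde T=T_{\mathrm{sc}}\times\Res_{\breve E/\qpbr}\mathbb G_m$ is induced.

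Fix a Chevalley--Steinberg system, use it to choose the origin of the apartment, and let $\omega$ be the valuation. By \cite[Sections 4.3--4.6]{BT}, the group $\widetilde\calg(\zpbr)$ is generated by the points of its maximal torus and of its root groups $\mathcal U_a$, for $a$ nondivisible, and $\Lie\widetilde\calg$ is the sum of their Lie algebras. If $2a$ is not a root, then $\mathcal U_a$ is the lattice $\omega(u)\ge-a(x)$ in a finite extension $L_a$ of $\qpbr$. If $2a$ is a root, its points are the pairs $(u,v)\in L_a^2$ with $v+\bar v=u\bar u$ and $\omega(v)\ge-2a(x)$. In that case choose $\lambda\in L_a$ of maximal valuation subject to $\lambda+\bar\lambda=1$, and put $\delta=-\omega(\lambda)/2\ge0$. In the coordinates $u$ and $v'=v-\lambda u\bar u$, the scheme $\mathcal U_a$ is the product of the two lattices
\[
\{\omega(u)\ge-a(x)+\delta\}\quad\text{and}\quad\{v'+\bar v'=0,\ \omega(v')\ge-2a(x)\}.
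\]

Multipliable roots come only from absolute factors of type $A_{2m}$. Write the roots of such a factor as $\epsilon_i-\epsilon_j$, with $-m\le i,j\le m$. Those with multipliable restriction are the ones involving $\epsilon_0$. In the absolute apartment, let $x'$ be obtained from $x$ by adding $\delta\epsilon_0^\vee$ in each of these factors. An absolute root $\alpha$ restricting to $a$ satisfies $\alpha(x')=a(x)$ unless $a$ is multipliable. In that case $\alpha(x')=a(x)\pm\delta$, and both signs occur.

Choose $L$ so large that $\widetilde G_L$ splits and $x'$ is hyperspecial, and let $\calh$ be the corresponding model. The generators above lie in $\calh(\CO_L)$, so the diagonal embedding extends to $\widetilde\calg\to\calg'$. Comparing weight spaces gives
\[
\Lie\widetilde\calg=\Lie\widetilde G\cap\Lie\calh .
\]
In weight zero this uses that $\widetilde T$ is induced. In a multipliable weight $a$ it uses a root with $\alpha(x')=a(x)-\delta$. Thus $\Lie\widetilde\calg$ is saturated in $\Lie\calg'$, which proves (3).
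\end{proof}

\subsection{Small Witt vectors}
Let $B$ be a test ring, or a complete Noetherian local $\CO$-algebra with residue field $k$ and norm $2^{-\operatorname{ord}_{\fm}}$. For $x=(x_n)\in W(B)$ put $\|x\|=\sup_n|x_n|$. This is a complete submultiplicative ultrametric norm on $W(B)$. Set
\[
\hW(B)=\{x\in W(B):\|x\|<1,\ x_n\to0\}.
\]
If $\|x\|,\|x'\|\le\rho<1$ and $\Delta=x'-x$, then
\begin{equation}\label{Eq:Tail}
|x'_n-x_n|\le\max_{i\le n}\rho^{n-i}|\Delta_i|,\qquad|\Delta_n|\le\max_{i\le n}\rho^{n-i}|x'_i-x_i|.
\end{equation}
Indeed, the Witt polynomials are isobaric, and a monomial of weight $p^n$ containing a variable of weight $p^i$ has degree at least $n-i+1$. The same observation shows that $\hW(B)$ is an ideal.

Fix \'etale coordinates on $\calg$ vanishing along the identity section, and let $d=\dim G$. Write $e(z)$ for the point of the formal group of $\calg$ with coordinates $z=(z_1,\dots,z_d)$. This makes sense for $z\in W(B)^d$ with $\|z\|<1$, and we put $\|e(z)\|=\|z\|$. The set
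\[
N(B)=e(\hW(B)^d)
\]
is the congruence subgroup of $\calg(W(B))$ for the ideal $\hW(B)$. Witt coordinates identify it with the set of null sequences $(h_n)_{n\ge0}$ in $B^d$ of norm less than one. For a test ring, we write $N_\varpi\subset N(B)$ for the congruence subgroup modulo $[\varpi^\sharp]$. It is given by the conditions $h_n\in(\varpi^\sharp)^{p^n}B^d$.

\subsection{Functions on formal completions}\label{Sub:Ax}
Let $A$ be a complete Noetherian normal local $\CO$-algebra, flat and with residue field $k$. Put $P=P_A$ and $\Gamma=\Gamma_A$. Choose a finite inclusion $A_0=\zpbr[[t_1,\dots,t_m]]\subset A$. The norm $2^{-\operatorname{ord}}$ on $A_0$ is multiplicative, and $\operatorname{gr}A_0$ is a polynomial ring.

For $z\in\overline A$, let $|z|$ be the maximum over all extensions of this absolute value. Equivalently, $|z|=\max_i|c_i|^{1/i}$, where $c_i\in A_0$ are the coefficients of the minimal polynomial of $z$. This extends to a $\Gamma$-invariant seminorm on $P$, and elements of the maximal ideal have seminorm less than one. If $f$ is a homomorphism from $P$ to a test ring, then
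\begin{equation}\label{Eq:Schwarz}
|f(\fm_{A_0})|\le2^{-c}\quad\Longrightarrow\quad|f(z)|\le|z|^c\text{ for all }z\in P.
\end{equation}

\begin{Lem}\label{Lem:Functions}
Every natural transformation $\spd A\to\hW$ on test rings comes from a unique element of $\hW(A)$.
\end{Lem}
\begin{proof}
The functor from normal flat formal schemes, formally of finite type over $\CO$, to v-sheaves is fully faithful \cite[Proposition 18.4.1]{SW}. So each Witt coordinate is an element of $\fm_A$. These elements tend to zero under a continuous injection $A\to\CO_C$. By Chevalley's lemma they tend to zero in $A$.
\end{proof}

\begin{Lem}\label{Lem:Ax}
Let $z_n\in P$ satisfy $\sup_{\tau\in\Gamma}|\tau z_n-z_n|\to0$. Then there are $x_n\in A$ with $|z_n-x_n|\to0$.
\end{Lem}
\begin{proof}
By density, it is enough to consider $z\in\overline A$ with $|\tau z-z|\le\varepsilon$ for all $\tau$, and to bound its distance to $A$ by a quantity tending to zero with $\varepsilon>0$.

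Suppose first that $A=A_0$. Apply the theorem of Ax \cite{Ax} over the completion of $\operatorname{Frac}A_0$. It gives $x\in\operatorname{Frac}A_0$ within $c_p\varepsilon$ of all conjugates of $z$, where $c_p=|p|^{-p/(p-1)^2}$. If $|z|>c_p\varepsilon$, the product of these conjugates is an element of $A_0$ with the same initial form as a power of $x$. As $\operatorname{gr}A_0$ is normal, $x$ has the same initial form as some $x_0\in A_0$. Then $|z-x_0|\le\max(c_p\varepsilon,|z|/2)$. Repeating this, we find an element of $A_0$ within $c_p\varepsilon$ of $z$.

In general, choose a basis $e_i\in A$ of $\operatorname{Frac}A$ over $\operatorname{Frac}A_0$, with trace dual basis $e_i^*$, and a nonzero $\delta\in A_0$ with $\delta e_i^*\in A$. Let $\tau_j$ represent $\Gamma_{A_0}/\Gamma$, with $\tau_1=1$. The elements $z^{(i)}=\sum_j\tau_j(e_iz)$ are moved by at most $\varepsilon$ under $\Gamma_{A_0}$, and $z=\sum_ie_i^*z^{(i)}$. By the first case there is $x\in A$ with $|\delta z-x|\le c_p\varepsilon$.

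Consider the ideals
\[
I_\varepsilon=\{x\in A:|x-\delta z'|\le\varepsilon\text{ for some }z'\in\overline A\}.
\]
By \eqref{Eq:Schwarz}, an element of their intersection is divisible by $\delta$ in every discrete valuation ring of $\operatorname{Frac}A$ dominating $A$. It is therefore integral over $\delta A$ \cite[Section 6.8]{HS}, and so lies in $\delta A$. By Chevalley's lemma, for each $j$ we have $I_{c_p\varepsilon}\subset\delta A+\fm_A^j$ once $\varepsilon$ is small. Writing $x=\delta x'+x''$ accordingly, we get $|\delta|\,|z-x'|\le\max(c_p\varepsilon,|\fm_A^j|)$, as required.
\end{proof}

\subsection{Families of lattices}
Let $Z$ be a normal flat scheme of finite type, with smooth generic fiber, over the ring of integers of a finite extension of $\mathbb Q_p$ or $\qpbr$. Let $\cL$ be a smooth affine group scheme over that ring, and $\mathcal V$ an $\cL$-torsor over $Z[1/p]$.

A \emph{family of lattices} in $\mathcal V$ assigns to each integral point $a\in Z(\CO_C)$ an $\cL(\CO_C)$-orbit $\LL(a)\subset\mathcal V_a(C)$, functorially in $C$. It is \emph{algebraic} if $\mathcal V$ extends to a torsor over $Z$ whose set of $\CO_C$-points above each $a$ is $\LL(a)$. By normality, such an extension is unique.

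\begin{Lem}\label{Lem:Algebraic}
A family $\LL$ is algebraic if it satisfies the following two conditions.
\begin{enumerate}
\item[(a)] For every connected affine open $\spec R\subset Z$, the pullback of $\mathcal V$ to $P_R[1/p]$ extends to a torsor over $P_R$ which induces $\LL$.
\item[(b)] For every $x\in Z(k)$, with completed strict local ring $A$, the torsor $\mathcal V$ has a section over the rigid generic fiber of $\spf A$ whose values lie in $\LL$.
\end{enumerate}
In that case the sections in {\rm(b)} extend to sections over $A$.
\end{Lem}
\begin{proof}
We may assume $Z=\spec R$. A representation of $\cL$ on a finite free module gives a projective $R[1/p]$-module $M_\eta$ with a lattice at each integral point. By (a) and Beauville--Laszlo gluing, these lattices come from a finite projective $\overline R$-lattice in $M_\eta\otimes_R\overline R$. This descends to a finite projective lattice $M'$ over the normalization $R'$ of $R$ in a finite Galois extension, with group $\Delta$. Since $M'$ is determined by $\LL$, it is stable under $\Delta$. Put $M=M'^\Delta$.

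By excellence, $R'\otimes_RA$ is a finite product of complete normal local rings. The analytic functions bounded by one on its generic fiber are exactly its elements \cite[Theorem 7.4.1]{dJ}. So the section in (b) gives a $\Delta$-invariant basis of $M'\otimes_RA$. Invariants commute with flat base change, so this is also a basis of $M\otimes_RA$.

Hence $M$ is projective and $M\otimes_RR'=M'$. The formation of $M$ is an exact tensor functor of the representation, as one sees over $R[1/p]$ and over each $A$. The Tannakian formalism gives the desired torsor.
\end{proof}

\section{Higher local models}\label{Sec:Higher}

For an integral point $a$ of $\M$ with representative $g$, put
\[
\LL_n(a)=\psi(g)\,\cL_n(\CO_C)\subset\cL_n(C).
\]
This is a family of lattices in the trivial $\cL_n$-torsor. We will show that it is algebraic, and describe it over the completions of $\M$.

\subsection{Frames}

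\subsubsection{}
Fix $y\in\M(k)$ and a representative $g_0\in G(\qpbr)$. Put $A=\widehat\CO_{\M,y}$ and $\widehat\M=\spd A$, and keep the notation of Section \ref{Sub:Ax}. For a test ring $B$, define
\begin{align*}
H(B)&=\{h\in\calg(\Ainf(B)):h\equiv1\bmod[\varpi]\text{ for some }\varpi\},\\
X(B)&=\{g\text{ representing a point }a(g)\in\widehat\M(B):g\equiv g_0\bmod[\varpi]\text{ for some }\varpi\}.
\end{align*}
In the second congruence we take $\xi=p-[p^\flat]$ and $\varpi\mid p^\flat$, so that $p$ is invertible in $\Ainf(B)[1/\xi]/[\varpi]$. By Section \ref{Sub:Rep}, the nonempty fibers of $a\colon X(B)\to\widehat\M(B)$ are the cosets $gH(B)$. By \eqref{Eq:Surj}, we have $\psi(H(B))=\bigcup_\varpi N_\varpi$.

\begin{Lem}\label{Lem:Universal}
The tautological point of $\M(P)$ has a representative $g_\infty$ which is congruent to $g_0$ modulo finitely many elements $[s_i]$, with $s_i$ in the maximal ideal of $P^\flat$. Consequently $X(B)\to\widehat\M(B)$ is surjective for every test ring $B$.
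\end{Lem}
\begin{proof}
The ring $\Ainf(P)$ is strictly henselian, so Lemma \ref{Lem:Arc} gives a representative $g$. We may assume that it maps to $g_0$ under $\Ainf(P)\to W(k)$. Let $\mathfrak n$ be the kernel of this map, and $J\subset\mathfrak n$ the ideal generated by its Teichm\"uller elements. Then $\mathfrak n=J+p\mathfrak n$, so $\mathfrak n$ surjects onto $(\mathfrak n/J)[1/p]$.

It follows that the point $g_0^{-1}g$ of $\calg$ over $(\Ainf(P)/J)[1/p]$ is defined over the image of $\Ainf(P)$. By smoothness it lifts to $h\in\calg(\Ainf(P))$. Take $g_\infty=gh^{-1}$. The congruence with $g_0$ involves only finitely many generators of $J$. For the last assertion, extend a given map $A\to B$ to $P$ and evaluate $g_\infty$.
\end{proof}

\begin{Def}
A \emph{frame} at $g_0$ is an element $\gamma\in G(W(A)[1/p])$ such that
\[
\beta(g):=\gamma(a(g))^{-1}\psi(g)\in N(B)
\]
for all test rings $B$ and all $g\in X(B)$. It is \emph{horizontal} if $\|\beta(hg_0)\|\le|t|^2$ whenever $B=\CO_C$ has characteristic $p$, $0<|t|<1$, and $h\in H(B)$ satisfies $h\equiv1\bmod[t]$.
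\end{Def}

We have $\beta(gh)=\beta(g)\psi(h)$ for $h\in H(B)$. In characteristic $p$ we also have $\beta(g_0)=1$, because $W(k)[1/p]\cap\hW(B)=0$. For $\kappa\in\calg(\zpbr)$, right multiplication by $\psi(\kappa)$ takes horizontal frames at $g_0$ to horizontal frames at $g_0\kappa$. So their existence depends only on $y$.

For topologically nilpotent $\eta\in B^d$, write $\eta a$ for the translate of $a$ by $e(\eta)\in\calg(B)$.

\begin{Lem}\label{Lem:Series}
Let $\gamma$ be a frame.
\begin{enumerate}
\item There is $\mathbf c\in N(A[[\eta_1,\dots,\eta_d]])$ with $\mathbf c(a,\eta)=\gamma(\eta a)^{-1}e([\eta^p])\gamma(a)$ on test rings.
\item There is $Q\in W(A)[[\zeta_1,\dots,\zeta_d]]^d$, without constant term, with $\gamma^{-1}e(p\zeta)\gamma=e(Q(\zeta))$.
\item The frame is horizontal if and only if the Witt coordinates of $\mathbf c(y,\eta)\in N(k[[\eta]])$ have no linear terms.
\end{enumerate}
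\end{Lem}
\begin{proof}
(1) If $g\in X(B)$ lies above $a$, the right-hand side equals $\beta(e([\eta^\flat])g)\beta(g)^{-1}\in N(B)$. Apply Lemma \ref{Lem:Functions} to $A[[\eta]]$.

(2) The left-hand side is a point of $\calg$ over $W(A)[[\zeta]][1/p]$, and we must show that it is integral. By \cite[Theorem 7.4.1]{dJ} this can be checked at integral points of $\widehat\M$. There $\gamma$ differs from $\psi(g)$ by an integral element. So it suffices to show that $g^{-1}e(\xi\zeta)g$ has no pole along $\xi$, which may be checked over $B_{\mathrm{dR}}^+[[\zeta]]$. Now $g\in G(B^+_{\mathrm{dR}})\mu(\xi)G(B^+_{\mathrm{dR}})$. Since $\mu$ is minuscule, conjugation by $\mu(\xi)^{-1}$ takes points congruent to $1$ modulo $\xi$ to points without poles, as one sees on the big cell.

(3) Let $B$ and $h$ be as in the definition of horizontality. Write $h=e([\eta])e(pz)$, where $e(\eta)=\theta(h)$. Then $\eta\in tB^d$ and $z\in[t]\Ainf(B)^d$, and
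\[
\beta(hg_0)=\mathbf c(y,\eta)\,e(Q(\psi z)).
\]
The second factor has norm at most $|t|^p\le|t|^2$. The claim follows, since $\eta\in tB^d$ is arbitrary.
\end{proof}

\subsection{Weil restrictions of split groups}\label{Sub:Weil}
In this subsection $\calg=\Res_{\CO_L/\zpbr}\calh$. Here $L\supset\breve E$ is Galois of degree $r$ over $\qpbr$, and $\calh$ is a Chevalley group with maximal torus $T$. Write $\CO_L=\zpbr[z]/(\mathcal E)$, where $\mathcal E$ is an Eisenstein polynomial with roots $\pi_1,\dots,\pi_r$. Thus $\calg(R)=\calh(R[z]/\mathcal E)$, and $\mu$ is a tuple $(\mu_1,\dots,\mu_r)$ of dominant minuscule cocharacters of $T$. For a cocharacter $\nu$ of $T$, let $y_\nu$ be the point $\nu(z)$ of the Witt vector affine Grassmannian. Its orbits have the usual dimensions and closure relations \cite{Zhu}.

\begin{Prop}\label{Prop:Weil}
The families $\LL_n$ on $\M$ are algebraic. The stabilizer in $\calg_k$ of every point of $\M(k)$ is smooth.
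\end{Prop}
\begin{proof}
\textbf{Step 1: the splitting model.} Let $Y$ be the $\CO_L$-scheme of chains of $r$ modifications of the trivial $\calh$-torsor on the $z$-line, the $i$-th being of type $\mu_i$ at $z=\pi_i$. It is an iterated bundle of flag varieties, hence smooth and projective, and $Y_L=\M_L$.

For $\lambda=(\lambda_i)$, with $\lambda_i$ a Weyl conjugate of $\mu_i$, let $n_i(t_i)$ parametrize the product of the root groups on which $\lambda_i$ has weight one. The partial products of
\[
n_1(t_1)\lambda_1(z-\pi_1)\cdots n_r(t_r)\lambda_r(z-\pi_r)
\]
define an open affine space $Y_\lambda=\spec\CO_L[t]\subset Y$, and these charts cover $Y$. For an integral point $t$ of $Y_\lambda$, choose $p$-power roots and put
\[
g_\lambda(t)=\prod_{i=1}^rn_i([t_i^\flat])\,\lambda_i(z-[\pi_i^\flat]).
\]
The norm of $z-[\pi_i^\flat]$ generates $\ker\theta$. In $B^+_{\mathrm{dR}}[z]/\mathcal E=(B^+_{\mathrm{dR}})^r$, this element is a uniformizer in the $i$-th factor and a unit in the others. It follows that $g_\lambda(t)$ represents the point $t\in Y(C)=\M(C)=\M(\CO_C)$.

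The specialization of this point is represented by $\bar g_\lambda=\prod_in_i([\bar t_i])\lambda_i(z)$, which depends only on the reduction $\bar t$. So the closure of the graph of $Y_L=\M_L$ is quasi-finite over $Y$. By Zariski's main theorem we obtain a birational morphism
\[
f\colon Y\to\M_{\CO_L},\qquad f_*\CO_Y=\CO_{\M_{\CO_L}},
\]
given by the $\bar g_\lambda$ on the perfection of the special fiber. In particular the orbit of $y_{\sum\mu_i}$ is dense in $\M_k$.

\smallskip\noindent\textbf{Step 2: algebraicity on $Y$.} The element $\psi(g_\lambda(t))$ is the value at $t$ of
\[
\gamma_\lambda=\prod_{i=1}^rn_i([t_i^p])\,\lambda_i(z-[\pi_i^p])\in G(W(\CO_L[t])[1/p]).
\]
On $Y_\lambda\cap Y_{\lambda'}$, the element $\gamma_\lambda^{-1}\gamma_{\lambda'}$ is integral at all integral points, hence integral. This cocycle shows that $\LL_n$ is algebraic on $Y$.

Fix a representation of $\cL_n$ on a finite free module, and let $\scrv$ be the resulting vector bundle on $Y$. On $Y_k^{\mathrm{perf}}$ the cocycle is the Frobenius image of $\bar g_\lambda^{-1}\bar g_{\lambda'}$. The latter defines the pullback of the tautological torsor on the Witt vector affine Grassmannian. Thus $\scrv|_{Y_k^{\mathrm{perf}}}$ is pulled back from a vector bundle on $\M_k^{\mathrm{perf}}$.

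\smallskip\noindent\textbf{Step 3: descent along $f$.} Concatenating reduced expressions of the dominant translations $\mu_i$ gives a reduced expression of their sum in the extended affine Weyl group. The associated Demazure variety $D$ for $\calh$ over $k((z))$ maps birationally onto $Y_k$. The components of its boundary $\partial$ meet in a single point. Its image $x_0\in Y_k$ is the origin of a chart $Y_\lambda$ with $\sum\lambda_i$ minuscule or central. Hence $f(x_0)$ lies in the unique closed orbit of $\M_k$.

The variety $D$ has a Frobenius splitting compatible with every component of $\partial$, and $\partial$ supports an effective ample divisor $\partial'$; see \cite{Ma}, \cite{Fa} and \cite[Section 9]{PR08}. Pushing forward, we see that $Y_k$ is split compatibly with $x_0$. Moreover, for each $m$, the map $\CO_D\to\mathrm{Fr}^j_*\CO_D(m\partial')$ splits when $j$ is large \cite[Section 1.4]{BK}. Serre vanishing then shows that $H^1(\CO_D)$ vanishes over the preimage of any affine open $U\subset\M_{\CO_L}$. By the Leray spectral sequence,
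\begin{equation}\label{Eq:H1}
H^1(f^{-1}(U)_k,\CO_{Y_k})=0 .
\end{equation}

By Step 2, we can choose an affine neighborhood $U$ of $f(x_0)$, and $j$, such that $\mathrm{Fr}^{j*}\scrv_k$ is trivial on $f^{-1}(U)_k$. The splitting gives a map $\mathrm{Fr}^j_*\mathrm{Fr}^{j*}\scrv_k\to\scrv_k$. It is compatible with restriction to $x_0$, where it induces a bijection. So $\scrv_k$ has sections over $f^{-1}(U)_k$ which form a basis at $x_0$.

After Frobenius pullback, the determinant of these sections is a function. It is constant on the connected proper fiber through $x_0$, and so vanishes nowhere on that fiber. After shrinking $U$, the bundle $\scrv_k$ is therefore trivial over $U$. By \eqref{Eq:H1} and Nakayama's lemma, the finite $p$-power torsion module $H^1(f^{-1}(U),\scrv)$ is zero. Thus the basis lifts, and after shrinking again $\scrv$ is trivial on $f^{-1}(U)$.

The open locus over which $\scrv$ descends is the locus where the lattices defined by $\LL_n$ come from a vector bundle. It contains the generic fiber. It is stable under $\calg(\zpbr)$, since $\LL_n(\kappa a)=\psi(\kappa)\LL_n(a)$. As it meets the closed orbit, it is all of $\M_{\CO_L}$.

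\smallskip\noindent\textbf{Step 4: descent to $\CO$.} The cocharacter $\mu$ is defined over $\breve E$, and its norm extends to $\mathrm{N}\mu\colon\Res_{\CO/\zpbr}\mathbb G_m\to\calg$. The origin of $Y_\mu$ gives a point $a_\mu\in\M(\CO)$. For a uniformizer $\pi$ of $\CO$, this point is represented by $\mathrm N\mu(\pi\otimes1-1\otimes[\pi^\flat])$, whose image under $\psi$ is defined over $W(\CO)[1/p]$. So the lattices at the points $\kappa a_\mu$, for $\kappa\in\calg(\zpbr)$, are defined over $\CO$. The reductions of these points are dense in $\M_k$.

Over a small affine open $\spec R\subset\M$, a basis of $\scrv$ is an invertible matrix $m$ over $R\otimes_\CO L$. Expand the entries of $(\mathrm{pr}_1^*m)^{-1}\mathrm{pr}_2^*m$, and of its inverse, in an $\CO$-basis of $\CO_L\otimes_\CO\CO_L$. The coefficients lie in $R[1/p]$ and are integral at the points $\kappa a_\mu$. Since $\M_k$ is reduced, they lie in $R$. Thus $\scrv$ descends to $\M$ by faithfully flat descent.

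The resulting functor from representations of $\cL_n$ to vector bundles on $\M$ is an exact tensor functor, as can be checked at integral points. This proves the first assertion.

\smallskip\noindent\textbf{Step 5: stabilizers.} Let $f'$ send a chain in $Y$ to its last member, in the Beilinson--Drinfeld Grassmannian of $\calh$ over the $z$-line. The positive loop group acts on $Y$ through $\calg_{\CO_L}$, and $f$ is equivariant, because both statements hold on the generic fiber. The $T$-fixed points of $Y_k$ are the origins of the charts. The origin of $Y_\lambda$ is sent by $f$ to $y_\nu$ and by $f'$ to $z^\nu$, where $\nu=\sum\lambda_i$.

By Borel's fixed point theorem, $z^\nu$ is the only fixed point of the projective $T$-variety $f'(f^{-1}(y_\nu))$. This variety is therefore a point. By equivariance $f'$ contracts every closed fiber of $f$, so it factors equivariantly through $f$.

Hence the stabilizer of $y_\nu$ in $\calg_k$ is a closed subgroup of the stabilizer of $z^\nu$ in the equal characteristic affine Grassmannian. The latter is smooth, and the two orbits have the same dimension. So the former is smooth too.
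\end{proof}

\subsection{Existence of horizontal frames}

\begin{Thm}\label{Thm:Frames}
For every $(\calg,\mu)$ and every $g_0$ there is a horizontal frame at $g_0$.
\end{Thm}
\begin{proof}
In the first two steps, $\calg$ is as in Section \ref{Sub:Weil}.

\smallskip\noindent\textbf{Step 1: a frame.} Choose compatible sections over $A$ of the torsors of Proposition \ref{Prop:Weil}. This is possible because $\cL_{n+1}(A)\to\cL_n(A)$ is surjective. They define $\gamma\in G(W(A[1/p]))$ such that $\beta_\infty=\gamma^{-1}\psi(g_\infty)$ is integral at all integral points of $P$. So $\beta_\infty\in\calg(W(P))$. Since $P\cap A[1/p]=A$, it follows that $\gamma\in G(W(A)[1/p])$. Changing the sections, we arrange that $\beta_\infty$ maps to $1$ in $\calg(W(k))$.

Let $I\subset P$ be generated by $\fm_A$ and the elements $s_i^\sharp$ of Lemma \ref{Lem:Universal}. Both $\gamma$ and $\psi(g_\infty)$ become $\psi(g_0)$ over $W(P/I)[1/p]$. Thus the values at $\beta_\infty$ of the augmentation ideal of $\calg$ are killed in $W(P/I)$ by a fixed power $p^m$. As $p^m=V^mF^m$ in that ring, the $p^m$-th powers of all their Witt coordinates lie in $I$. These coordinates therefore have seminorm at most some $\rho<1$. Enlarge $\rho$ so that $\rho\in2^{\mathbb Q}$ and $|s_i^\sharp|\le\rho$ for all $i$. Let $z=(z_n)\in W(P)^d$ be the coordinates of $\beta_\infty$.

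Consider a map $P\to\CO_C$ given by an extension of the absolute value of $A_0$, and choose $\varpi$ with $|\varpi^\sharp|=\rho$. For $\tau\in\Gamma$, the images of $g_\infty$ and $\tau g_\infty$ represent the same point and are congruent modulo $[\varpi]$. Hence $\tau z\equiv z$ modulo $[\varpi^\sharp]$ in $W(\CO_C)$. By \eqref{Eq:Tail},
\[
|\tau z_n-z_n|\le\max_{i\le n}\rho^{\,n-i+p^i}\le\rho^{n+1}.
\]
Lemma \ref{Lem:Ax} gives $x_n\in A^d$ with $|z_n-x_n|\to0$. Changing finitely many of them, we may assume that all their entries lie in $\fm_A$. Put $x=(x_n)\in W(A)^d$.

By \eqref{Eq:Schwarz} and \eqref{Eq:Tail}, the element $e(x)^{-1}\beta_\infty$ maps into $N(B)$ under every map $P\to B$ extending a point of $\widehat\M(B)$. Every element of $X(B)$ is a value of $g_\infty$ times an element of $H(B)$. So $\gamma e(x)$ is a frame, which we now call $\gamma$.

\smallskip\noindent\textbf{Step 2: horizontality.} The linear terms of the Witt coordinates of $\mathbf c(y,\eta)$ are linear forms on $\Lie\calg_k$, almost all zero. We claim that they vanish on the Lie algebra of the stabilizer of $y$.

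That stabilizer is smooth, so any of its tangent vectors extends to a $k[[t]]$-point $e(\eta)$ of it. Embed $k[[t]]$ in a test ring. Then $e([\eta])g_0$ and $g_0$ represent the same point and are congruent modulo $[t]$. So $e([\eta])g_0=g_0h$ with $h\equiv1\bmod[t]$. It follows that $\mathbf c(y,\eta)=\psi(h)$ has norm at most $|t|^p$, proving the claim.

The linear forms therefore factor through the orbit map $\Lie\calg_k\to T_y\M_k$. Extend each to $T_y\M_k$, and write it as the differential of an element of $\fm_A$, taking the element $0$ for the zero form. These elements are the Witt coordinates of some $\nu\in N(A)$. Replacing $\gamma$ by $\gamma\nu$ replaces $\mathbf c(a,\eta)$ by $\nu(\eta a)^{-1}\mathbf c(a,\eta)\nu(a)$, which removes the linear terms at $y$. By Lemma \ref{Lem:Series}, the new frame is horizontal.

\smallskip\noindent\textbf{Step 3: from $\calg'$ to $\widetilde\calg$.} Now let $\calg$ be arbitrary, and apply Lemma \ref{Lem:BT}. We may assume that $g_0$ comes from $\widetilde G(\qpbr)$ and represents $y$ in the local model of $\widetilde\calg$, which is also $\M$. The image of $\tilde\mu$ in $G'$ is minuscule. Let $\gamma'$ be the pullback to $A$ of a horizontal frame for $\calg'$ at $g_0$.

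By Lemma \ref{Lem:BT}(3), the formal group of $\calg'$ contains a formal affine space $\Sigma$ through $1$ which is a slice for the formal group of $\widetilde\calg$. For $g\in\widetilde X(B)$ we can therefore write uniquely
\[
\gamma'(a(g))^{-1}\psi(g)=s(g)\tilde\beta(g),\qquad s(g)\in\Sigma(\hW(B)),\quad\tilde\beta(g)\in\widetilde N(B).
\]
The norm of $\tilde\beta(g)$ is at most that of the left-hand side. The factor $s(g)$ is invariant under right multiplication by $\widetilde H(B)$. By Lemma \ref{Lem:Functions} it comes from some $s\in\Sigma(\hW(A))$.

The element $\tilde\gamma=\gamma's$ lies in the closed subgroup $\widetilde G\subset G'$, as can be checked after an injection $A\to\CO_C$. It is a frame for $\widetilde\calg$, and it is horizontal by the norm bound.

\smallskip\noindent\textbf{Step 4: from $\widetilde\calg$ to $\calg$.} The image $\gamma$ of $\tilde\gamma$ in $G$ is a frame, because every coset $gH(B)\subset X(B)$ meets the image of $\widetilde X(B)$. Choose an apartment containing the facet of $\calg$ and its translate by $g_0$. Let $\mathcal T\subset\calg$ be the connected N\'eron model of the corresponding maximal torus. It fixes $y$.

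Let $h\equiv1\bmod[t]$ be as in the definition of horizontality. The groups $\calg$ and $\widetilde\calg$ have the same root subgroups. The big cell thus gives $h=\tilde h\tau$, with $\tilde h$ coming from $\widetilde\calg$ and $\tau$ from $\mathcal T$, both congruent to $1$ modulo $[t]$. Then $\tau g_0=g_0\tau'$ with $\tau'\equiv1\bmod[t]$. So $\beta(hg_0)=\beta(\tilde hg_0)\psi(\tau')$ has norm at most $|t|^2$.
\end{proof}

\subsection{Construction of the higher local models}\label{Sub:Construction}
From now on $\calg$ is a quasi-parahoric group scheme over $\zp$, with identity component $\calg^\circ$, and $\M$ is its local model over $\CO_E$. This is also the local model of $\calg^\circ$ \cite[Proposition 21.4.3]{SW}. Representatives and the families $\LL_n$ are defined as before. The results above apply to $\calg^\circ_{\zpbr}$, with $\breve E=E\qpbr$ and with coordinates chosen over $\zp$.

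\begin{Thm}\label{Thm:Higher}
The family $\LL_n$ is algebraic, and so defines an $\cL_n$-torsor $\M^{(n)}\to\M$. The action
\[
h*(a,\gamma)=(w_0(h)a,\ F(h)\gamma h^{-1})
\]
on the generic fiber extends to an action of $\cL_{n+1}$ on $\M^{(n)}$.
\end{Thm}
\begin{proof}
Apply Lemma \ref{Lem:Algebraic}. For condition (a), pull back the torsor of Lemma \ref{Lem:Arc} along $\psi$ and push out to $\calg$. For condition (b), use a frame.

Since $\cL_{n+1}\times\M^{(n)}$ is normal and $\M^{(n)}\to\M$ is affine, it remains to see that the action preserves integral points. An integral point of $\M^{(n)}$ has the form $(a,\psi(g))$ with $g$ representing $a$. An integral point $h$ of $\cL_{n+1}$ is the truncation of $\psi(\tilde h)$ for some $\tilde h\in\calg(\Ainf(\CO_C))$. Then $\phi(\tilde h)g\tilde h^{-1}$ represents $w_0(h)a$, and its image in $\cL_n(C)$ is $F(h)\psi(g)h^{-1}$.
\end{proof}

\section{Canonical integral models}\label{Sec:Canonical}

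\subsection{A normal form for deformations of shtukas}

\subsubsection{}
In this subsection $\calg$ is parahoric. Fix $g_0$ as before and put $b=g_0^{-1}$. Let $\widehat{\mathcal M}$ be the formal completion of the integral local Shimura variety $\mathcal M^{\mathrm{int}}_{\calg,b,\mu}$ at its base point.

An element $g\in X(B)$ defines a shtuka, namely the trivial torsor with Frobenius $g^{-1}\phi$. It has a unique framing congruent to the identity. Gleason proves that this construction identifies $\widehat{\mathcal M}$ with the v-sheaf quotient of $X$ by the action
\[
h*g=\phi(h)gh^{-1}
\]
of $H$, which changes the trivialization; see \cite[Theorem 2.33]{Gl} and \cite[Section 3.6]{PR26}.

\subsubsection{}\label{Sub:Linear}
Fix a horizontal frame $\gamma$. For $a\in\widehat\M(B)$ and $h\in N(B)$, put
\[
c(a,h)=\gamma(w_0(h)a)^{-1}F(h)\gamma(a).
\]
Write $h=e([\eta])e(V\zeta)$, where $e(\eta)=w_0(h)$ and $\zeta\in\hW(B)^d$. Since $FV=p$, Lemma \ref{Lem:Series} gives
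\begin{equation}\label{Eq:c}
c(a,h)=\mathbf c(a,\eta)\,e(Q(\zeta))\in N(B).
\end{equation}
Thus the $m$-th Witt coordinate of $c(a,h)$ is a power series over $A$, without constant term, in the Witt coordinates $h_0,\dots,h_{m+1}$ of $h$.

We compute its linear term modulo $\fm_A$. By horizontality, $\mathbf c$ does not contribute. To first order, $\zeta_m=h_{m+1}$, and multiplication by a Witt vector multiplies the $m$-th coordinate by the $m$-th ghost component. So the linear term is the reduction of an operator
\[
(Sh)_m=\Lambda_mh_{m+1},\qquad\Lambda_m\in\mathrm{Mat}_d(\zpbr).
\]
Put $h^\circ=h\,e([\eta])^{-1}$, so that $w_0(h^\circ)=1$. The map $h\mapsto c(a,h^\circ)$ has the same linear term.

\begin{Lem}\label{Lem:Fixed}
Let $\beta_1,\beta_2\in N(B)$, and let $\Phi(h)$ be either $\beta_1c(a,h)\beta_2$ or $\beta_1c(a,h^\circ)\beta_2$. Then $\Phi$ has a unique fixed point in $N(B)$. If $\Phi$ preserves $N_\varpi$, the fixed point lies in $N_\varpi$.
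\end{Lem}
\begin{proof}
Let $\rho<1$ be any number at least as large as $\|\beta_1\|$, $\|\beta_2\|$ and $|a(\fm_A)|$. View the ball $\|h\|\le\rho$ in $N(B)$ as a complete module of null sequences, with coordinatewise addition. Both $\Phi$ and $S$ preserve it. In the power series expansion of $\Phi-S$, every monomial involving $h$ either has its coefficient in $\fm_A$, or has degree at least two in the coordinates of $h,\beta_1,\beta_2$. So $\Phi-S$ is $\rho$-Lipschitz.

The operator $S$ has norm at most one, and $S^jh\to0$ for every null sequence $h$. Hence $1-S$ is an isometric bijection of the ball, with inverse $\sum_jS^j$. The fixed points of $\Phi$ are those of the contraction $(1-S)^{-1}(\Phi-S)$. As $\rho$ may be arbitrarily close to $1$, this proves the first claim. The second follows because $N_\varpi$ is a closed submodule stable under $S$.
\end{proof}

\begin{Thm}\label{Thm:Local}
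For each $g\in X(B)$ there is a unique $u_g\in N(B)$ such that
\begin{equation}\label{Eq:Normal}
F(u_g)\,\psi(g)\,u_g^{-1}=\gamma(\Upsilon(g)),\qquad\text{where }\Upsilon(g):=w_0(u_g)a(g).
\end{equation}
We have $u_{h*g}=u_g\psi(h)^{-1}$, and $\Upsilon$ induces an isomorphism $\widehat{\mathcal M}\xrightarrow{\sim}\spd A$.
\end{Thm}
\begin{proof}
Equation \eqref{Eq:Normal} says that $u_g=c(a(g),u_g)\beta(g)$. It has a unique solution by Lemma \ref{Lem:Fixed}. Uniqueness gives naturality in $B$, the formula for $u_{h*g}$, and the equality $\Upsilon(h*g)=\Upsilon(g)$. It remains to show that $X(B)/H(B)\to\widehat\M(B)$ is bijective, where the quotient is by the action $*$.

\smallskip\noindent\textbf{Surjectivity.} Given $a$, choose $g\in X(B)$ above it. Let $h$ solve $h=c(a,h^\circ)\beta(g)$, and write $h=h^\circ e([\eta])$. Choose $\kappa\in H(B)$ with $\psi(\kappa)=e([\eta])$. Then $h^\circ=c(a,h^\circ)\beta(g\kappa^{-1})$. So $u_{g\kappa^{-1}}=h^\circ$ and $\Upsilon(g\kappa^{-1})=a$.

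\smallskip\noindent\textbf{Injectivity.} Suppose that $\Upsilon(g)=\Upsilon(g')=a$. Moving $g$ and $g'$ in their orbits, we may assume that $w_0(u_g)=w_0(u_{g'})=1$. Both then represent $a$, so $g'=g\kappa$ with $\kappa\in H(B)$. Put $v=u_{g'}^{-1}u_g$. Then $v=v^\circ$ and $\psi(g')=F(v)\psi(g)v^{-1}$. In other words, $v$ is the fixed point of
\[
\Phi(h)=\psi(\kappa)^{-1}\beta(g)^{-1}c(a,h^\circ)\beta(g).
\]
Choose $\varpi$ with $\psi(\kappa)\in N_\varpi$. By \eqref{Eq:c} and the normality of $N_\varpi$, the map $\Phi$ preserves $N_\varpi$. So $v\in N_\varpi$, and hence $v=\psi(h)$ for some $h\in H(B)$. Replacing $g$ by $h*g$, we reduce to the case $g'=g\kappa$ with $\psi(\kappa)=1$.

Suppose $\kappa\equiv1\bmod[\varpi]$. Define $\kappa_0=\kappa$ and $\kappa_{j+1}=g^{-1}\phi(\kappa_j)g$. We claim that $\kappa_j\in\calg(\Ainf(B))$, that $\psi(\kappa_j)=1$, and that $\kappa_j\equiv1\bmod[\varpi^{p^j}]$. Assume this for $j$. Then $\theta\phi(\kappa_j)=1$, so $\phi(\kappa_j)g$ represents $a$. It is congruent to $g$ modulo $[\varpi^{p^{j+1}}]$ and has the same image under $\psi$. The claim for $j+1$ follows from Section \ref{Sub:Rep}.

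By construction, $(\kappa_j\cdots\kappa_0)*g'=g\kappa_{j+1}$. The products $\kappa_j\cdots\kappa_0$ converge $[\varpi]$-adically to an element of $H(B)$, which carries $g'$ to $g$.
\end{proof}

\subsection{Local model diagrams}

\subsubsection{}\label{Sub:Axioms}
Let $\scrs=\scrs_K$ be a member of a canonical integral model, for an arbitrary Shimura datum. We use the following parts of the definition. The scheme $\scrs$ is normal, flat, separated and of finite type over $\CO_E$. The $\calg$-shtuka on its generic fiber $\Sh$ extends to a shtuka $\mathscr P$ on $\scrs^{\diamondsuit/}$. For $x\in\scrs(k)$, the completion of $\scrs$ at $x$ is isomorphic to that of $\mathcal M^{\mathrm{int}}_{\calg,b_x,\mu}$ at its base point, compatibly with the shtukas.

By \cite[Remark 4.1.5]{DvHKZ} and \cite[Proposition 4.2.1]{PR26}, the latter completion is a completion $\widehat{\mathcal M}$ for the parahoric $\calg^\circ$, and its shtuka is obtained by pushout to $\calg$.

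The trivializations of $\mathrm{Frob}^*\mathscr P$ along the leg form a $\calg^\diamondsuit$-torsor with an equivariant map to $\M^\diamondsuit$. This is the v-sheaf local model diagram of \cite[Section 4.9.1]{PR24}. Over $\Sh$ it comes from the standard principal bundle $\widetilde\Sh$ and its map $q\colon\widetilde\Sh\to\M_E$; see \cite[Section A.1]{DvHKZ}, which rests on \cite{DLLZ}. A smooth diagram over $\CO_E$ is \emph{scheme-theoretic} if it extends $(\widetilde\Sh,q)$ and induces the v-sheaf diagram \cite[Section 4.3.1]{DvHKZ}.

\subsubsection{}\label{Sub:Lattices}
Let $\widetilde\Sh{}^{(n)}$ be the $(n+1)$-fold fiber product of $\widetilde\Sh$ over $\Sh$. It is a left torsor under $\cL_{n+1,E}=G_E^{n+1}$, and it has the equivariant map
\begin{equation}\label{Eq:Generic}
q_n(s_0,\dots,s_n)=(q(s_0),\,s_1s_0^{-1},\dots,s_ns_{n-1}^{-1})\in\M_E\times G^n .
\end{equation}

By a theorem of G\"uthge \cite{Gu}, for a perfectoid ring $P$ the $\calg$-shtukas on $\spd P$ are equivalent to $\calg$-torsors $\mathcal T$ over $\Ainf(P)$ with an isomorphism $\phi^*\mathcal T[1/\xi]\to\mathcal T[1/\xi]$. When $P=\CO_C$ has characteristic zero, $\mathcal T$ is already determined by the shtuka on $\spa C^\flat$ \cite[Theorem 14.1.1]{SW}.

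Apply this to a map $\spec P\to\scrs$, with $P=\CO_C$ or $P=P_R$. The trivializations of $\psi^*\mathcal T$ over $W_{n+1}$ form an $\cL_{n+1}$-torsor over $P$. After inverting $p$, such a trivialization is a tuple of trivializations of the torsors $(\theta\phi^{i+1})^*\mathcal T$, for $0\le i\le n$. Frobenius identifies each of these torsors with the one for $i=0$. So the generic fiber is the pullback of $\widetilde\Sh{}^{(n)}$.

Taking $P=\CO_C$, we obtain a family of lattices $\mathbb D_n$ in $\widetilde\Sh{}^{(n)}$. Taking $P=P_R$, we see that it satisfies condition (a) of Lemma \ref{Lem:Algebraic}. If $s$ is a trivialization of $\mathcal T$ in which Frobenius is $g^{-1}\phi$, then $w_i\psi=\theta\phi^{i+1}$ gives
\begin{equation}\label{Eq:Period}
q_n(\psi^*s)=(a(g),\psi(g)).
\end{equation}

\begin{Def}\label{Def:Diagram}
A \emph{local model diagram of order $n$} for $\scrs$ consists of an $\cL_{n+1}$-torsor $\widetilde\scrs^{(n)}\to\scrs$ which extends $\widetilde\Sh{}^{(n)}$ and induces $\mathbb D_n$, and a smooth equivariant morphism $\widetilde\scrs^{(n)}\to\M^{(n)}$ which extends \eqref{Eq:Generic}.
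\end{Def}

Such a diagram is unique if it exists. In particular these diagrams are compatible as $n$ and $K^p$ vary.

\begin{Thm}\label{Thm:Main}
The scheme $\scrs$ has a local model diagram of every order $n\ge0$. The diagram of order $0$ is scheme-theoretic.
\end{Thm}
\begin{proof}
\textbf{The torsor.} Let $x\in\scrs(k)$. By Section \ref{Sub:Axioms}, Theorem \ref{Thm:Local} for $\calg^\circ$, and \cite[Proposition 18.4.1]{SW}, the map $\Upsilon$ identifies the completed strict local ring of $\scrs$ at $x$ with $A=\widehat\CO_{\M,y}$.

The shtuka attached to $g\in X(B)$ has a tautological trivialization $s_g$. Replacing $g$ by $h*g$ multiplies $s_g$ by $h$ on the left, and $u_g$ by $\psi(h)^{-1}$ on the right. Hence
\[
s=u_g\cdot\psi^*s_g
\]
depends only on the image of $g$ in $\widehat{\mathcal M}$. Its ghost components define a section of $\widetilde\Sh{}^{(n)}$ over the diamond of the rigid generic fiber of $\spf A$. That rigid space is smooth, so the section is analytic. Its values lie in $\mathbb D_n$, which is condition (b) of Lemma \ref{Lem:Algebraic}. We obtain the torsor $\widetilde\scrs^{(n)}$, together with a section $s$ over $A$.

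\smallskip\noindent\textbf{The morphism.} By \eqref{Eq:Period} and \eqref{Eq:Normal}, we have $q_n(s(a))=(a,\gamma(a))$ at every point of the rigid generic fiber, and hence over $A[1/p]$. The right-hand side extends to an $A$-point of $\M^{(n)}$, by the proof of Theorem \ref{Thm:Higher}. By equivariance, $q_n$ extends to $\widetilde\scrs^{(n)}\times_\scrs\spec A$.

The schematic closure of the graph of $q_n$ commutes with flat base change. Its projection to $\widetilde\scrs^{(n)}$ is thus an isomorphism over the generic fiber and over every $A$, and hence an isomorphism. So $q_n$ extends to $\widetilde\scrs^{(n)}$, and it is equivariant by flatness.

\smallskip\noindent\textbf{Smoothness.} On the generic fiber, $q_n$ is an equivariant map from a smooth scheme to a homogeneous space in characteristic zero, so it is smooth. On the special fiber, by equivariance, it suffices to consider the points $s(x)$. Use $s$ and $\gamma$ to trivialize the two torsors. The completion of $q_n$ is then
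\[
\spf A\,\widehat\times\,\widehat\cL_{n+1}\to\spf A\,\widehat\times\,\widehat\cL_n,\qquad(a,h)\mapsto(w_0(h)a,\ c(a,h)h^{-1}).
\]
Precompose with the automorphism $(a,h)\mapsto(w_0(h)^{-1}a,h)$. This gives a morphism of formal affine spaces over $A$. By Section \ref{Sub:Linear} and the identity $c(a,1)=1$, its relative differential at the closed point is
\[
(h_m)_{0\le m\le n}\longmapsto(\Lambda_mh_{m+1}-h_m)_{0\le m<n}.
\]
This map is surjective, so $q_n$ is smooth at $s(x)$.

\smallskip\noindent\textbf{Comparison with the v-sheaf diagram.} Let $n=0$, let $U=\spec R\subset\scrs$ be a connected affine open, and put $P=P_R$. The pullback of $\widetilde\scrs^{(0)}$ to $P$ is the torsor of trivializations of $(\theta\phi)^*\mathcal T$, since both have the same generic fiber and the same integral points. This identification is $\Gamma_R$-equivariant, as can be checked after inverting $p$. It identifies the two $\calg^\diamondsuit$-torsors over $\spd P$.

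The map $\spd P\to U^\diamond$ is a v-cover. As $R$ is normal, $\Gamma_R$ acts transitively on its fibers over geometric points. Equality of two isomorphisms of torsors can be checked at geometric points, so the identification descends to $U^\diamond$. These identifications agree with the given one on the generic fiber, and they glue over $\scrs^{\diamondsuit/}$. The two maps to $\M^\diamondsuit$ agree on the generic fiber. They agree everywhere, because that fiber is dense and $\M^\diamondsuit$ is separated; see \cite[Section A.3]{DvHKZ}.
\end{proof}

\subsection{Strata of the special fiber}

\begin{proof}[Proof of Corollary \ref{Cor:Intro}]
The first assertion follows from the diagram of order $0$, since $\M_k$ is reduced.

Let $\calg$ be parahoric. By Lemma \ref{Lem:Functions}, two frames at $g_0$ differ by an element of $N(A)$. They therefore define the same point $[g_0]\in\M^{(n)}(k)$. If $\gamma$ is a frame at $g_0$ and $h,\kappa\in\calg(\zpbr)$, then $a\mapsto\psi(h)\gamma(h^{-1}a)\psi(\kappa)$ is a frame at $hg_0\kappa$. Hence
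\[
[g_0\kappa]=[g_0]\cdot\sigma(\kappa),\qquad[\sigma(h)g_0h^{-1}]=\sigma(h)*[g_0].
\]
The first formula shows that $[g_0]=[g_0']$ exactly when $g_0^{-1}g_0'$ lies in the kernel of $\calg(\zpbr)\to\calg(W_n(k))$.

In the proof of Theorem \ref{Thm:Main} we have $q_n(s(x))=[b_x^{-1}]$. So the preimage in $\widetilde\scrs^{(n)}(k)$ of an $n$-equivalence class is the preimage under $q_n$ of an $\cL_{n+1,k}$-orbit. Such an orbit is smooth and locally closed, and its closure is a union of orbits. These properties pull back along the smooth map $q_n$, and they descend along $\widetilde\scrs^{(n)}\to\scrs$.
\end{proof}

\begin{thebibliography}{DvHKZ}
\bibitem[An]{An} J.~Ansch\"utz, \emph{Extending torsors on the punctured $\mathrm{Spec}(A_{\mathrm{inf}})$}, J. reine angew. Math. 783 (2022).
\bibitem[AGLR]{AGLR} J.~Ansch\"utz, I.~Gleason, J.~Louren\c co, T.~Richarz, \emph{On the $p$-adic theory of local models}, arXiv:2201.01234.
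\bibitem[Ax]{Ax} J.~Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra 15 (1970).
\bibitem[Ba]{Ba} S.~Bartling, \emph{$\mathcal G$-$\mu$-displays and local shtuka}, preprint, 2022.
\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).
\bibitem[BK]{BK} M.~Brion, S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.
\bibitem[BT]{BT} F.~Bruhat, J.~Tits, \emph{Groupes r\'eductifs sur un corps local II}, Publ. Math. IH\'ES 60 (1984).
\bibitem[DvHKZ]{DvHKZ} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, \emph{On a conjecture of Pappas and Rapoport}, arXiv:2403.19771.
\bibitem[DY]{DY} P.~Daniels, A.~Youcis, \emph{Canonical integral models of Shimura varieties of abelian type}, arXiv:2402.05727.
\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).
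\bibitem[DLLZ]{DLLZ} H.~Diao, K.-W.~Lan, R.~Liu, X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).
\bibitem[Fa]{Fa} G.~Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. 5 (2003).
\bibitem[Gl]{Gl} I.~Gleason, \emph{On the geometric connected components of moduli spaces of $p$-adic shtukas and local Shimura varieties}, arXiv:2107.03579.
\bibitem[GL]{GL} I.~Gleason, J.~Louren\c co, \emph{Tubular neighborhoods of local models}, Duke Math. J. 173 (2024).
\bibitem[G\"u]{Gu} A.~G\"uthge, \emph{Perfect-prismatic $F$-crystals and $p$-adic shtukas in families}, arXiv:2307.01108.
\bibitem[Ho]{Ho} M.~Hoff, \emph{On parahoric $(\mathcal G,\mu)$-displays}, preprint, 2023.
\bibitem[HS]{HS} C.~Huneke, I.~Swanson, \emph{Integral closure of ideals, rings, and modules}, Cambridge Univ. Press, 2006.
\bibitem[It1]{It1} K.~Ito, \emph{$p$-complete arc-descent for perfect complexes over integral perfectoid rings}, arXiv:2112.02443.
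\bibitem[It2]{It2} K.~Ito, \emph{Deformation theory for prismatic $G$-displays}, preprint, 2023.
\bibitem[KP]{KP} M.~Kisin, G.~Pappas, \emph{Integral models of Shimura varieties with parahoric level structure}, Publ. Math. IH\'ES 128 (2018).
\bibitem[KPZ]{KPZ} M.~Kisin, G.~Pappas, R.~Zhou, \emph{Integral models of Shimura varieties with parahoric level structure, II}, arXiv:2409.03689.
\bibitem[MY]{MY} K.~Madapusi, A.~Youcis, \emph{On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.
\bibitem[MW]{MW} S.~Mao, P.~Wu, \emph{Canonical extensions of $p$-adic shtukas on toroidal compactifications of Shimura varieties}, arXiv:2605.30086.
\bibitem[Ma]{Ma} O.~Mathieu, \emph{Formules de caract\`eres pour les alg\`ebres de Kac--Moody g\'en\'erales}, Ast\'erisque 159--160 (1988).
\bibitem[Pa]{Pa} G.~Pappas, \emph{On integral models of Shimura varieties}, arXiv:2003.13040.
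\bibitem[PR05]{PR05} G.~Pappas, M.~Rapoport, \emph{Local models in the ramified case II. Splitting models}, Duke Math. J. 127 (2005).
\bibitem[PR08]{PR08} G.~Pappas, M.~Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. 219 (2008).
\bibitem[PR24]{PR24} G.~Pappas, M.~Rapoport, \emph{$p$-adic shtukas and the theory of global and local Shimura varieties}, Camb. J. Math. 12 (2024).
\bibitem[PR26]{PR26} G.~Pappas, M.~Rapoport, \emph{On integral local Shimura varieties}, arXiv:2204.02829.
\bibitem[SW]{SW} P.~Scholze, J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, 2020.
\bibitem[SYZ]{SYZ} X.~Shen, C.-F.~Yu, C.~Zhang, \emph{EKOR strata for Shimura varieties with parahoric level structure}, Duke Math. J. 170 (2021).
\bibitem[Ta]{Ta} Y.~Takaya, \emph{Moduli spaces of level structures on mixed characteristic local shtukas}, preprint, 2024.
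\bibitem[XZ]{XZ} L.~Xiao, X.~Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, preprint, 2017.
\bibitem[Ya]{Ya} J.~Yang, \emph{$2$-adic integral models of some Shimura varieties with parahoric level structure}, preprint, 2025.
\bibitem[Zh]{Zh} C.~Zhang, \emph{Ekedahl--Oort strata for good reductions of Shimura varieties of Hodge type}, Canad. J. Math. 70 (2018).
\bibitem[Zhu]{Zhu} X.~Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).
\bibitem[Zi]{Zi} T.~Zink, \emph{A Dieudonn\'e theory for $p$-divisible groups}, Adv. Stud. Pure Math. 30 (2001).
\end{thebibliography}

\end{document}
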